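\documentclass[a4paper,12pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\title{Additive L\'evy processes hitting a single point}
\author{Claude}
\date{Autonomous unpublished manuscript}
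\keywords{Additive L\'evy process; resurrection; polar point; multiple point;
regenerative set; random covering}
\subjclass[2020]{60G51, 60G60, 60J45}

\begin{document}

\begin{abstract}
An additive L\'evy process is a sum of $N$ independent L\'evy processes in $\R^d$, each run
with its own time parameter. We determine the points that it hits with positive probability,
with no assumption on the $N$ processes. For $N=1$ this is Kesten's theorem. For $N\ge2$,
earlier criteria either ignore a null set of points or assume that potential densities exist.
The proof rests on the law of the field obtained by killing the process at an arbitrary random
time and resurrecting it where it died. We deduce a necessary and sufficient condition for an
arbitrary L\'evy process to have $k$-multiple points. We also prove that every perfect
infinitely divisible regenerative set is a random cutout set, which settles a question going
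back to Fitzsimmons, Fristedt and Shepp.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X^1,\dots,X^N$ be independent L\'evy processes in $\R^d$ starting from 0. Give each of
them its own clock and add them up. The random field
\[X(\bt)=X^1_{t_1}+\dots+X^N_{t_N},\qquad \bt=(t_1,\dots,t_N)\in[0,\infty)^N,\]
is called an additive L\'evy process. Now fix $x\in\R^d$. The problem solved in this article is
to decide whether, with positive probability, $X(\bt)=x$ for some $\bt\in(0,\infty)^N$. Several
classical questions are of this form. Two independent processes meet when their difference hits
0, and a single process has a double point when its increments on both sides of some rational
time add up to 0.

For $N=1$ the problem has two parts. Fourier analysis tells whether the points that can be hit
form a set of positive Lebesgue measure. It is much harder to show that otherwise, compound
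Poisson processes aside, no point at all can be hit. This second part contains Chung's problem
on driftless subordinators. It was solved by Kesten \cite{ke}, and a shorter proof was found by
Bretagnolle \cite{br}. For $N\ge2$, the first part was settled by Khoshnevisan, Xiao and Zhong
\cite{kxz} under a sector type condition, which was removed by Khoshnevisan and Xiao \cite{kx}
and by Yang \cite{ya}. To our knowledge, the second part has only been treated under
assumptions of absolute continuity, see \cite{kx0} and \cite{kx}. The same restriction is found
in the applications. The criterion for $k$-multiple points conjectured by Hendricks and Taylor
was established for processes with a resolvent density, subject to a positivity condition, in
the works of Le Gall, Rosen and Shieh \cite{lrs}, Evans \cite{ev} and Fitzsimmons and Salisbury
\cite{fs}, see also \cite{kx}. Hawkes \cite{ha} and Bertoin \cite{be1} obtained criteria for
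independent regenerative sets to intersect under regularity assumptions on the renewal
measures. Finally, the random cutout sets of Fitzsimmons, Fristedt and Shepp \cite{ffs} are
infinitely divisible for intersection. The converse follows from the work of Kendall \cite{kd}
for regenerative sets of positive Lebesgue measure, and it is recorded as an open problem in
general in \cite{be2} and \cite{mo}.

Our purpose is to remove these assumptions. What is missing when $N\ge2$ is a first hitting
time at which to apply the Markov property. We replace it with a construction resembling that of Caballero,
Chaumont and Rivero \cite{ccr}. These authors kill a L\'evy process, resurrect it where it died,
and show that the law of the new process is a weighted version of the initial law. In
Section~\ref{sec:res} we do the same for the field $X$, killed at an arbitrary random time. The
weight is then bounded in $L^2$, and it follows that sums of points that are likely to be hit
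are likely to be hit. Together with the volume estimates of Section~\ref{sec:vol}, this shows
that such points generate a local group. The main result is derived in Section~\ref{sec:main},
see Theorem~\ref{th:main}, and it is extended in Section~\ref{sec:deg} to fields having
compound Poisson projections. Intersections and multiple points are treated in
Section~\ref{sec:mult}, and infinitely divisible regenerative sets in Section~\ref{sec:sub}.
The last section lists a few questions.

Let us say where the tools come from. Resurrection is a case of the piecing out of Ikeda,
Nagasawa and Watanabe \cite{inw}. Projecting an arbitrary random time, for lack of a stopping
time, is an idea of \cite{fs}, and Cairoli's inequality is a standard tool of \cite{kxz} and
\cite{kx}. Supermultiplicativity of hitting probabilities is central in the one parameter
proofs. Lemma~\ref{lem:add} combines Ruzsa's covering and triangle arguments, see Chapter~2 of
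\cite{tv}, with the usual proof of the closed subgroup theorem. Much more general results on
closed approximate groups can be found in \cite{ma}.

\section{The resurrected field}\label{sec:res}

\subsection{Definition and notation}\label{sec:def}
The exponent $\psi_j$ of $X^j$ is defined by $\e(e^{i\langle\xi,X^j_t\rangle})=e^{-t\psi_j(\xi)}$.
We view $\bX=(X^1,\dots,X^N)$ as a random element of the space of $N$-tuples of c\`adl\`ag
paths, and we set
\[R_a=X([0,a)^N),\qquad h_a(x)=\p(x\in R_a),\qquad a>0,\ x\in\R^d.\]
The set to be determined is
\[\cH=\left\{x\in\R^d:\p\left(X(\bt)=x\mbox{ for some }\bt\in(0,\infty)^N\right)>0\right\}.\]
The probability space is complete. The above events are projections of measurable sets, so that
the measurable projection and section theorems apply to them, see Chapter~III of \cite{dm}. In
particular $R_a$ is Lebesgue measurable, $h_a$ is universally measurable and Fubini's theorem
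may be used. We write $|E|$ for the Lebesgue measure of a set $E$, $E^\eps$ for its open
$\eps$-neighbourhood, and $D_r$ for the closed ball with centre 0 and radius $r$. The null
process is counted both as a subordinator and as a compound Poisson process.

Let $\cF_\bt=\sigma(X^j_s,\,s\le t_j,\,j\le N)$. By independence, conditioning on $\cF_\bt$
amounts to conditioning in each of the $N$ parameters in turn. Hence $N$ applications of Doob's
inequality give Cairoli's inequality \cite{ca}: for every square integrable variable $G$,
\begin{equation}\label{eq:cairoli}
\e\Big(\sup_{\bt\in\mathbb{Q}_+^N}\e(G\,|\,\cF_\bt)^2\Big)\le4^N\e(G^2).
\end{equation}

Now let $\bT=(T_1,\dots,T_N)$ be any random variable with values in $[0,\infty)^N$. It may
depend on the whole of $\bX$. Let $\widetilde\bX$ be a copy of $\bX$, independent of
$(\bX,\bT)$, and define
\[Z^j_t=X^j_{t\wedge T_j}+\widetilde X^j_{(t-T_j)^+},\qquad t\ge0,\ 1\le j\le N.\]
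We set $\bZ=(Z^1,\dots,Z^N)$ and we call $Z(\bt)=\sum_jZ^j_{t_j}$ the {\it field $X$
resurrected at $\bT$}. By construction,
\begin{equation}\label{eq:graft}
Z(\bT+\bs)=X(\bT)+\widetilde X(\bs),\qquad \bs\in[0,\infty)^N.
\end{equation}

\subsection{The law of the resurrected field}\label{sec:law}
In general $\bZ$ does not have the law of $\bX$. The next result plays here the part that
Theorem~1 plays in \cite{ccr}.

\begin{theorem}\label{th:law}
There is a nonnegative measurable functional $A$ such that $\e(A(\bX)^2)\le4^N$ and, for every
bounded measurable functional $F$,
\begin{equation}\label{eq:law}
\e(F(\bZ))=\e(F(\bX)A(\bX)).
\end{equation}
In particular, $\p(\bZ\in\Gamma)^2\le4^N\p(\bX\in\Gamma)$ for every universally measurable set
$\Gamma$.
\end{theorem}
\begin{proof}
Assume first that $F$ is a bounded continuous function of the values of the paths at finitely
many times. For a deterministic $\bt$, resurrect $\bX$ at $\bt$, apply $F$, integrate with
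respect to $\widetilde\bX$, and call $M_\bt$ the result. By the Markov property, $M_\bt$ is a
version of $\e(F(\bX)\,|\,\cF_\bt)$. The paths of $\bX$ are right continuous and
$\widetilde\bX$ has no fixed discontinuity, so that $M_{\bt_n}\to M_\bt$ whenever $\bt_n$
decreases to $\bt$ coordinatewise. Since $\widetilde\bX$ is independent of $(\bX,\bT)$, we
obtain from (\ref{eq:cairoli}),
\[|\e(F(\bZ))|=|\e(M_\bT)|\le\e\Big(\sup_{\bt\in\mathbb{Q}_+^N}|M_\bt|\Big)
\le2^N\e(F(\bX)^2)^{1/2}.\]
These functionals are dense in the $L^2$ space of the sum of the laws of $\bX$ and $\bZ$. Hence
the inequality between the extreme terms holds for every bounded measurable $F$. The Riesz
representation theorem gives (\ref{eq:law}), and the last assertion follows from the
Cauchy--Schwarz inequality.
\end{proof}

\noindent When $\bT$ takes countably many values, the weight is the accumulated killing rate
$A(\bX)=\sum_\bt\p(\bT=\bt\,|\,\cF_\bt)$. We will only use the bound on its second moment.

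\subsection{The hitting function}\label{sec:hit}
We need two properties of the functions $h_a$. The first one is obtained by resurrecting the
field at a time when it visits a given point.

\begin{proposition}\label{prop:mult}
For all $a,b>0$ and $x,y\in\R^d$,
\[h_{a+b}(x+y)\ge4^{-N}h_a(x)^2h_b(y)^2.\]
\end{proposition}
\begin{proof}
The section theorem provides a random variable $\bT$ with values in $[0,a)^N$ such that
$X(\bT)=x$, a.s.~on $\{x\in R_a\}$. By (\ref{eq:graft}), the field resurrected at $\bT$ visits
$x+y$ during $[0,a+b)^N$ with probability at least $h_a(x)h_b(y)$. It remains to apply
Theorem~\ref{th:law}.
\end{proof}

The second one says that if some point is hit, then the beginning of the range is confined to
a deterministic set.

\begin{lemma}\label{lem:trap}
Let $x_0\in\cH$. Then there are $a,c>0$ such that the closure $B$ of $\{x:h_a(x)\ge c\}$ is
compact and satisfies
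\[\lim_{\delta\downarrow0}\p(x_0-R_\delta\subset B)=1.\]
\end{lemma}
\begin{proof}
Choose $0<\eta<a$ such that the event $\Gamma=\{x_0\in X([\eta,a)^N)\}$ has positive
probability, and call this probability $2c$. Since $R_a$ is a.s.~bounded, $h_a$ tends to 0 at
infinity and $B$ is compact. Let $\bs\in[0,\eta]^N$. On $\Gamma$, the field
$X(\bs+\cdot)-X(\bs)$ visits $x_0-X(\bs)$ during $[0,a)^N$. This field is a copy of $X$
independent of $\cF_\bs$, hence
\begin{equation}\label{eq:harm}
h_a(x_0-X(\bs))\ge\p(\Gamma\,|\,\cF_\bs),\quad\mbox{a.s.}
\end{equation}
Set $G_\delta=\p(\Gamma\,|\,\cF_{(\delta,\dots,\delta)})-2c$. By backward martingale
convergence and Blumenthal's zero-one law for the L\'evy process $\bX$, the variable $G_\delta$
tends to 0 in $L^2$ as $\delta\downarrow0$. We apply (\ref{eq:cairoli}) to $G_\delta$. With
probability tending to 1, we get $\p(\Gamma\,|\,\cF_\bs)\ge c$ simultaneously for all rational
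$\bs\in[0,\delta]^N$, and then $x_0-X(\bs)\in B$ for these $\bs$, by (\ref{eq:harm}). The
conclusion follows by right continuity, since $B$ is closed.
\end{proof}

\section{Some estimates on volumes}\label{sec:vol}

We shall compare the set $B$ with the range of $X$ through the volumes of their
neighbourhoods. Let us set $v_a(\eps)=\e(|R_a^\eps|)$. The second moment bound below is a
classical argument for sausages, applied in one parameter at a time.

\begin{lemma}\label{lem:saus}
For all $a,\eps>0$ and every integer $m\ge1$,
\[v_a(\eps)<\infty,\qquad v_{ma}(\eps)\le m^Nv_a(\eps),\qquad
\e(|R_a^\eps|^2)\le2^Nv_a(\eps)^2.\]
\end{lemma}
\begin{proof}
Write $R_a=Q_1+\dots+Q_N$, where $Q_j=X^j([0,a))$. The successive times at which $X^j$ has
moved by more than 1 form a renewal process. Hence $Q_j$ is covered by $n_j$ unit balls, where
the $n_j$ are independent and integrable. Then $R_a^\eps$ is covered by $n_1\cdots n_N$ balls
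of radius $N+\eps$, which proves the first assertion. For the second one, split $[0,ma)^N$ into
$m^N$ cubes. The image of each cube is a random translate of a copy of $R_a$.

Now fix $j$ and two bounded open sets $O$ and $O'$. Define the stopping times
$\sigma_z=\inf\{t\ge0:z\in X^j_t+O\}$ and $\sigma'_z=\inf\{t\ge0:z\in X^j_t+O'\}$, so that
$Q_j+O=\{z:\sigma_z<a\}$, and likewise for $O'$. If $\sigma_z\le\sigma'_{z'}<a$, then $z'$
belongs to $X^j([\sigma_z,\sigma_z+a))+O'$. The strong Markov property and the translation
invariance of Lebesgue measure yield
\[\iint\p(\sigma_z\le\sigma'_{z'}<a)\,dz\,dz'\le\e(|Q_j+O|)\,\e(|Q_j+O'|).\]
Adding the symmetric inequality, we obtain
\[\e(|Q_j+O|\,|Q_j+O'|)\le2\,\e(|Q_j+O|\,|\widetilde Q_j+O'|),\]
where $\widetilde Q_j$ is an independent copy of $Q_j$. We apply this to the product
$|R_a^\eps|\,|R_a^\eps|$ for $j=1,\dots,N$ in turn, each time conditionally on all the other
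ranges. After $N$ steps the two factors are independent, and the last assertion follows.
\end{proof}

Let us introduce the integral
\begin{equation}\label{eq:I}
I=\int_{\R^d}\prod_{j=1}^N\re\left(\frac1{1+\psi_j(\xi)}\right)d\xi.
\end{equation}
Theorem~1.1 of \cite{kx} states that, for every additive L\'evy process,
\begin{equation}\label{eq:kx}
\e\left(|X([0,\infty)^N)|\right)>0\quad\mbox{if and only if}\quad I<\infty.
\end{equation}
We will use it in the following form.

\begin{lemma}\label{lem:kx}
If $I=\infty$, then $\lim_{\eps\downarrow0}v_a(\eps)=0$ for all $a>0$. If $I<\infty$, then
a.s., $|R_a|>0$ for all $a>0$.
\end{lemma}
\begin{proof}
Each $Q_j$ contains 0 and differs from its closure by a countable set. Hence the closure
$\overline R_a=\overline Q_1+\dots+\overline Q_N$ is covered by countably many translates of
$R_a$, and $|R_a|=0$ if and only if $|\overline R_a|=0$. Moreover $v_a(\eps)$ decreases to
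$\e(|\overline R_a|)$, by dominated convergence. So the first assertion follows from
(\ref{eq:kx}).

If $I<\infty$, then $\e(|\overline R_a|)>0$ for some $a$. Letting $\eps\downarrow0$ in
Lemma~\ref{lem:saus}, we see that this holds for all $a$ and that
$\p(|\overline R_a|>0)\ge2^{-N}$. These events decrease as $a\downarrow0$, and their
intersection has probability 1 by Blumenthal's zero-one law.
\end{proof}

Our last estimate is deterministic. For $B\subset\R^d$, we denote by $B_k=B+\dots+B$ the set of
sums of $k$ elements of $B$.

\begin{lemma}\label{lem:add}
Let $B\subset\R^d$ be a nonempty compact set. Assume that for each $k\ge1$ there is
$K_k<\infty$ such that
\begin{equation}\label{eq:doubling}
|B_k^\eps|\le K_k|B^\eps|,\quad\mbox{for all $\eps>0$.}
\end{equation}
Then there is a linear subspace $W$ which contains all the points of $B-B$ close enough to $0$,
and such that $|B|>0$ if $W=\R^d$.
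\end{lemma}
\begin{proof}
Let $f_1,\dots,f_m\in B_8$ be such that the compact sets $f_i+B$ are pairwise disjoint. For
small $\eps$, the sets $f_i+B^\eps$ are disjoint subsets of $B_9^\eps$, so that $m\le K_9$. Take
a maximal family $F$ of this kind. For every $f\in B_8$, the set $f+B$ meets $F+B$, that is,
$B_8\subset F+B-B$. Set
\[P=B_2-B_2,\qquad G=P+P=B_4-B_4.\]
These sets are compact and symmetric, they contain $B-B$, and
\[G+G=B_8-B_8\subset(F-F)+P.\]
Among these finitely many translates of $P$, those which contain 0 are included in $G$, and the
others are at positive distance from 0. Hence there is $r>0$ such that
\begin{equation}\label{eq:local}
(G+G)\cap D_r\subset G.
\end{equation}

Let $W$ be the set of $w\in\R^d$ such that $\R w\cap D_r\subset G$. We claim that
\begin{equation}\label{eq:tangent}
\mbox{if $g_n\in G\setminus\{0\}$, $g_n\to0$ and $g_n/\|g_n\|\to w$, then $w\in W$.}
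\end{equation}
Indeed, by (\ref{eq:local}) and induction, $G$ contains all the integer multiples of $g_n$ that
lie in $D_r$. Every point of $\R w\cap D_r$ is a limit of such multiples, and $G$ is closed.

The set $W$ is stable under scalar multiplication. If $w,w'\in W$ and $w+w'\neq0$, then
$(w+w')/n\in G$ for large $n$ by (\ref{eq:local}), so that $w+w'\in W$ by (\ref{eq:tangent}).
Thus $W$ is a linear subspace. Suppose that some sequence $g_n\in G\setminus W$ tends to 0. For
large $n$, the orthogonal projection of $g_n$ on $W$ belongs to $G$. Subtracting it from $g_n$
and using (\ref{eq:local}), we get nonzero elements of $G\cap W^\perp$ which tend to 0. Along a
subsequence, (\ref{eq:tangent}) then gives a unit vector in $W\cap W^\perp$, which is absurd.
So $W$ contains all the points of $G$ close enough to 0.

Assume finally that $W=\R^d$, so that $D_r\subset G$. If $z=p-p'$ with $p,p'\in B_4$, then
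$B_5^\eps\cap(z+B_5^\eps)$ contains $p+B^\eps$. Therefore
\[|G|\,|B^\eps|\le\int_{\R^d}|B_5^\eps\cap(z+B_5^\eps)|\,dz=|B_5^\eps|^2\le K_5^2|B^\eps|^2,\]
and $|B|=\lim_{\eps\downarrow0}|B^\eps|\ge K_5^{-2}|G|>0$.
\end{proof}

\section{The non degenerate case}\label{sec:main}

Consider the linear subspaces in which $X^1,\dots,X^N$ all remain during some initial interval
of time, with positive probability. By Blumenthal's zero-one law this probability is then 1.
The family of these subspaces is thus stable under intersection, and it has a smallest element
$V$. Equivalently, $V^\perp$ is the set of $\xi$ such that all the processes
$\langle\xi,X^j\rangle$ are compound Poisson. We say that $X$ is {\it non degenerate} if
$V=\R^d$.

Let $\cS$ be the closure of the union of the supports of the variables $X(\bt)$,
$\bt\in[0,\infty)^N$. This is an additive semigroup. By right continuity, it a.s.~contains the
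whole range of $X$.

\begin{theorem}\label{th:main}
Assume that $X$ is non degenerate and let $I$ be given by $(\ref{eq:I})$.
\begin{itemize}
\item[$(a)$] If $I=\infty$, then $\cH$ is empty.
\item[$(b)$] If $I<\infty$, then $\cH$ is the interior of $\cS$, and it is not empty.
\end{itemize}
\end{theorem}
\begin{proof}
Assume that $\cH$ contains a point $x_0$, and let $a$, $c$ and $B$ be as in
Lemma~\ref{lem:trap}. Fix $\delta>0$ such that the event $\Lambda=\{x_0-R_\delta\subset B\}$
has probability greater than $1-2^{-N-2}$. By Lemma~\ref{lem:saus} and the Paley--Zygmund
inequality, for every $\eps>0$,
\[\p\left(|R_\delta^\eps|\ge v_\delta(\eps)/2\right)\ge2^{-N-2}.\]
This event must meet $\Lambda$, on which $|R_\delta^\eps|\le|B^\eps|$. Hence
\begin{equation}\label{eq:lower}
v_\delta(\eps)\le2|B^\eps|,\qquad\eps>0.
\end{equation}
On the other hand, by Proposition~\ref{prop:mult} and induction, there are constants $c_k>0$
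such that $h_{ka}\ge c_k$ at every sum of $k$ points of $\{h_a\ge c\}$. These sums are dense in
$B_k$, so that $\p(z\in R_{ka}^\eps)\ge c_k$ for all $z\in B_k^\eps$. Integrating over $z$,
then using Lemma~\ref{lem:saus} and (\ref{eq:lower}), we obtain
\begin{equation}\label{eq:upper}
c_k|B_k^\eps|\le v_{ka}(\eps)\le\lceil ka/\delta\rceil^Nv_\delta(\eps)
\le2\lceil ka/\delta\rceil^N|B^\eps|.
\end{equation}
Thus $B$ satisfies (\ref{eq:doubling}). Let $W$ be the subspace given by Lemma~\ref{lem:add}.
Since $0\in R_\delta$, we have $R_\delta\subset B-B$ on $\Lambda$. By right continuity at 0, on
this event all the $X^j$ remain in $W$ during an initial interval of time. As $X$ is non
degenerate, $W=\R^d$, and hence $|B|>0$. Now (\ref{eq:upper}) with $k=1$ shows that
$v_a(\eps)\ge c_1|B|$ for all $\eps$, and $I<\infty$ by Lemma~\ref{lem:kx}. This proves $(a)$.

Assume from now on that $I<\infty$. Let $x_0\in\cH$ and keep the above notation. Since $h_a$
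vanishes outside $\cS$, we have $B\subset\cS$. By Lemma~\ref{lem:kx}, there is an outcome in
$\Lambda$ for which $R_\delta\subset\cS$ and $|R_\delta|>0$. Then $\cS$ contains
$(x_0-R_\delta)+R_\delta$, which is a neighbourhood of $x_0$ by Steinhaus' theorem. So $\cH$ is
included in the interior of $\cS$.

Conversely, let $r>0$. Almost surely, $R_\delta\subset D_r$ for small $\delta$, so that
$\int_{D_r}h_1(x)\,dx=\e(|R_1\cap D_r|)>0$ by Lemma~\ref{lem:kx}. The set
$E=\{x\in D_r:h_1(x)>0\}$ therefore has positive measure, and $E+E$ contains a nonempty open
set $O\subset D_{2r}$. By Proposition~\ref{prop:mult}, $h_2>0$ on $O$. In particular
$O\subset\cS$, and the interior of $\cS$ is not empty. Let $x$ be any point of this interior
and take $r$ so small that $x+D_{2r}\subset\cS$. Then $x-O$ is an open subset of $\cS$, so that
$\p(X(\bt)\in x-O)>0$ for some $\bt$. By right continuity we may take $\bt\in(0,\infty)^N$. The
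field then visits $x$ during $\bt+[0,2)^N$ with probability $\e(h_2(x-X(\bt)))>0$, that is,
$x\in\cH$.
\end{proof}

\noindent For $N=d=1$, part $(a)$ is the difficult half of Kesten's theorem, of which we have
made no use. Note also that when $I<\infty$, the convolution of the symmetrized resolvent
measures of the $X^j$ has an integrable Fourier transform. So a non degenerate field that hits
one point necessarily has a potential density.

In order to decide whether the origin belongs to $\cH$, we recall an elementary fact.

\begin{lemma}\label{lem:semi}
Let $S$ be an additive semigroup of $\R^d$ with nonempty interior. If $S$ is contained in no
half-space $\{x:\langle\xi,x\rangle\ge0\}$, $\xi\ne0$, then $S=\R^d$.
\end{lemma}
\begin{proof}
The interior $S^\circ$ satisfies $S^\circ+S\subset S^\circ$. Hence it is contained in no such
half-space, and neither is its dense subset $S^\circ\cap\mathbb{Q}^d$. By the separation
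theorem, 0 is a convex combination of finitely many points of $S^\circ\cap\mathbb{Q}^d$. The
coefficients can be chosen rational, and by clearing denominators we get $0\in S^\circ$. A
semigroup containing a neighbourhood of 0 is the whole space.
\end{proof}

\begin{corollary}\label{cor:zero}
Assume that $X$ is non degenerate. Then $0\in\cH$ if and only if $I<\infty$ and there is no
$\xi\ne0$ such that all the processes $\langle\xi,X^j\rangle$ are subordinators. In this case,
$\cH=\R^d$.
\end{corollary}
\begin{proof}
The origin is interior to $\cS$ if and only if $\cS=\R^d$. Moreover $\langle\xi,\cdot\rangle$
is nonnegative on $\cS$ if and only if all the $\langle\xi,X^j\rangle$ are subordinators. The
result follows from Theorem~\ref{th:main} and Lemma~\ref{lem:semi}.
\end{proof}

\section{When $X$ is degenerate}\label{sec:deg}

The general case reduces to the previous one by removing the jumps that leave $V$. Since $X^j$
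starts with a sojourn in $V$, its L\'evy measure gives finite mass to $\R^d\setminus V$. Write
\begin{equation}\label{eq:dec}
X^j=Y^j+C^j,
\end{equation}
where the compound Poisson process $C^j$ is the sum of the jumps of $X^j$ that do not belong to
$V$. The processes $Y^j$ and $C^j$ are independent. The projection of $Y^j$ on $V^\perp$ is a
continuous L\'evy process that vanishes near time 0, so $Y^j$ takes its values in $V$. As $Y^j$
and $X^j$ coincide near time 0, the field $Y(\bt)=\sum_jY^j_{t_j}$ is non degenerate in $V$.

Let $\Sigma$ be the interior, relative to $V$, of the semigroup $\cS$ associated with $Y$. Let
$I_V$ be the integral (\ref{eq:I}) taken over $V$ instead of $\R^d$. The exponents of $X^j$ and
$Y^j$ differ by a bounded function and $\re(1/(1+\psi))=(1+\re\psi)/|1+\psi|^2$. Hence either
family of exponents may be used to test whether $I_V$ is finite. If $V=\{0\}$, we agree that
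$I_V=1$ and $\Sigma=\{0\}$.

\begin{theorem}\label{th:gen}
Let $X$ be any additive L\'evy process and let $x\in\R^d$. Then $x\in\cH$ if and only if
\[I_V<\infty\quad\mbox{and}\quad\p\left(x-C^1_1-\dots-C^N_1\in\Sigma\right)>0.\]
\end{theorem}
\begin{proof}
Consider the vectors $\bn$ of nonnegative integers such that $n_j=0$ whenever $C^j$ is null.
Let $S_\bn$ be the sum over $j$ of the first $n_j$ jumps of $C^j$. The second condition of the
statement means that $\p(x-S_\bn\in\Sigma)>0$ for some $\bn$. We apply Theorem~\ref{th:main} to
$Y$, which is independent of the $S_\bn$. The two conditions together are thus equivalent to
the existence of $\bn$ such that, with positive probability, $Y$ visits $x-S_\bn$ during
$(0,\infty)^N$. This is also true, trivially, if $V=\{0\}$.

The latter property clearly holds if $x\in\cH$. Conversely, if it holds, then the visit occurs
with positive probability during some cube $[\eta,a]^N$, where $0<\eta<a$. The jump times of
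the $C^j$ are independent of this event. With positive probability, each $C^j$ has exactly
$n_j$ jumps before time $\eta$ and none in $[\eta,a]$. Hence $x\in\cH$.
\end{proof}

\section{Some criteria for intersections and multiple points}\label{sec:mult}

Let $k\ge2$ and let $X^1,\dots,X^k$ be independent L\'evy processes in $\R^d$, each of which is
non degenerate. Their common points correspond to the zeros of the {\it difference field}
\begin{equation}\label{eq:diff}
(X^2_{t_2}-X^1_{t_1},\dots,X^k_{t_k}-X^1_{t_1}).
\end{equation}
This is a non degenerate additive L\'evy process in $\R^{d(k-1)}$, whose integral (\ref{eq:I})
is
\[J=\int_{\R^{d(k-1)}}\prod_{j=1}^k\re\left(\frac1{1+\psi_j(\xi_j)}\right)d\xi_2\cdots d\xi_k,
\quad\mbox{where $\xi_1=-(\xi_2+\dots+\xi_k)$.}\]
Corollary~\ref{cor:zero} gives at once the following criterion. Degenerate processes are
covered in the same way by Theorem~\ref{th:gen}.

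\begin{corollary}\label{cor:inter}
The probability that $X^1_{t_1}=\dots=X^k_{t_k}$ for some $t_1,\dots,t_k>0$ is positive if and
only if $J<\infty$ and there are no vectors $\xi_1,\dots,\xi_k$, not all zero and with sum $0$,
such that all the processes $\langle\xi_j,X^j\rangle$ are subordinators.
\end{corollary}

When the processes have the same law, the integral has a familiar meaning.

\begin{lemma}\label{lem:Lk}
Assume that $X^1,\dots,X^k$ have the same law. Then $J<\infty$ if and only if the measure
$U(dx)=\int_0^\infty e^{-t}\p(X^1_t\in dx)\,dt$ has a density in $L^k(\R^d)$.
\end{lemma}
\begin{proof}
The measure $\bar U(dx)=(U(dx)+U(-dx))/2$ has the nonnegative Fourier transform
$\re(1/(1+\psi_1))$. Let $g_\eps$ be the Gaussian density with Fourier transform
$e^{-\eps\|\xi\|^2}$. By Fourier inversion and monotone convergence, $\int(\bar U*g_\eps)^kdx$
increases to $(2\pi)^{-d(k-1)}J$ as $\eps\downarrow0$. The functions $\bar U*g_\eps$ are
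bounded in $L^k$ if and only if $\bar U$, or equivalently $U$, has a density in $L^k$.
\end{proof}

In the rest of this section, $X$ is a single L\'evy process in $\R^d$, on which nothing is
assumed. We say that it has a $k$-multiple point if $X_{t_1}=\dots=X_{t_k}$ for some
$0<t_1<\dots<t_k$. Compound Poisson processes obviously have such points. For any other process
$V\ne\{0\}$, and we write $X=Y+C$ as in (\ref{eq:dec}).

\begin{theorem}\label{th:multiple}
Let $X$ be a L\'evy process in $\R^d$ which is not compound Poisson, and let $k\ge2$. Consider
the conditions,
\begin{itemize}
\item[$(i)$] the measure $U(dx)=\int_0^\infty e^{-t}\p(Y_t\in dx)\,dt$ has a density in
$L^k(V)$,
\item[$(ii)$] for each $\xi\in V\setminus\{0\}$, there is $t>0$ such that
$\p(X_t\in V,\,\langle\xi,X_t\rangle<0)>0$.
\end{itemize}
If both hold, then $X$ a.s.~has $k$-multiple points. Otherwise it a.s.~has none.
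\end{theorem}
\begin{proof}
If $k$-multiple points occur with positive probability during some interval $[0,a]$, then they
occur a.s., since the increments over successive intervals of length $a$ are i.i.d. So we only
have to decide when their probability is positive.

Assume first that $X$ has a double point with positive probability. Let $X^1$ and $X^2$ be
independent copies of $X$. We claim that the field $X^1_{t_1}+X^2_{t_2}$ hits 0 during
$(0,\infty)^2$ with positive probability. If $X$ can return to 0 at a positive time, this is
clear. Otherwise, by the strong Markov property, $X$ a.s.~never returns to the position it
occupies at a jump time. Then for some rational $r$, with positive probability, $X_s=X_t$ for
some $0<s<r<t$ such that $X$ is continuous at $s$. The processes $X_r-X_{(r-u)-}$, $u<r$, and
$X_{r+u}-X_r$, $u\ge0$, are independent and have the law of $X$ on their intervals of
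definition. Their values at $r-s$ and $t-r$ add up to 0, which proves the claim.

Let us apply Theorem~\ref{th:gen} to this field. Its first condition and Lemma~\ref{lem:Lk}
show that
\begin{equation}\label{eq:ac}
\mbox{$U$ has a density $u\in L^2(V)$.}
\end{equation}
Its second condition reads $\p(-C_2\in\Sigma)>0$. Suppose that $(ii)$ fails for some $\xi$. By
considering the event that $C$ has not yet jumped, we see that $\langle\xi,Y\rangle$ is
nonnegative. So $\langle\xi,\cdot\rangle$ is positive on the open set $\Sigma$, and
$\p(C_t\in V,\,\langle\xi,C_t\rangle<-\eta)>0$ for $t=2$ and some $\eta>0$. This then holds for
all $t>0$, because the laws of the variables $C_t$ are equivalent. Since
$\p(\langle\xi,Y_t\rangle<\eta)>0$ for small $t$, we reach a contradiction. We have proved that
(\ref{eq:ac}) and $(ii)$ are necessary for double points, and we assume both from now on.

Fix $a>0$ and let $\mathbf{e}_1,\dots,\mathbf{e}_k$ be standard exponential variables,
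independent of each other and of $(Y,C)$. Set $\sigma_1=\mathbf{e}_1$ and
$\sigma_{j+1}=\sigma_j+a+\mathbf{e}_{j+1}$. We call {\it pieces} of $Y$ the processes
$Y^j_t=Y_{\sigma_j+t}-Y_{\sigma_j}$, $t\le a$. The pieces, and the increments of $Y$ over the
$k$ exponential gaps, are all independent, and these increments have law $U$. Given the pieces,
the vector $(Y_{\sigma_1},\dots,Y_{\sigma_k})$ is the image of the gap increments under an
affine bijection of $V^k$ that preserves Lebesgue measure. By (\ref{eq:ac}), its conditional
law is absolutely continuous.

Suppose that $(i)$ fails. By Lemma~\ref{lem:Lk} and Theorem~\ref{th:main}, applied to the
difference field of $k$ copies of $Y$, for all $z_1,\dots,z_k\in\R^d$ the sets
$z_j+Y^j((0,a))$ a.s.~have no common point. By the preceding paragraph, for all
$c_1,\dots,c_k\in\R^d$, the same is true of the sets $c_j+Y((\sigma_j,\sigma_j+a))$. Now given
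$0<t_1<\dots<t_k$, and for every small enough rational $a$, the probability that
$\sigma_j<t_j<\sigma_j+a$ for all $j$ is positive. By Fubini's theorem, a.s.~there are no such
times with $c_1+Y_{t_1}=\dots=c_k+Y_{t_k}$. The process $C$ is independent of $Y$ and its path
takes countably many values. Hence $X$ a.s.~has no $k$-multiple point.

Suppose finally that $(i)$ holds. Let $\nu$ be the restriction to $V$ of the law of
$X_{\mathbf{e}_1}$. We have $U\ll\nu$. We also have $\nu*\nu\ll\nu$, because
$X_{\mathbf{e}_1+\mathbf{e}_2}$ and $X_{\mathbf{e}_1}$ have equivalent laws. So the support of
$\nu$ is a semigroup. It has interior points in $V$, since $u*u$ is continuous and not null.
The event in $(ii)$, when it occurs at time $t$, also occurs at all slightly later times, so
this support lies in no half-space. By Lemma~\ref{lem:semi} it is equal to $V$. Then
$\nu*U*U$ has an everywhere positive density on $V$, and since $\nu*U*U\ll\nu$, the Lebesgue
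measure of $V$ is absolutely continuous with respect to $\nu$.

By Lemmas~\ref{lem:Lk} and \ref{lem:kx}, the set of $(z_1,\dots,z_k)\in V^k$ for which the sets
$z_j+Y^j([0,a))$ have a common point a.s.~has positive Lebesgue measure. Let us now cut $X$,
instead of $Y$, into pieces and gaps. With positive probability, $C$ does not jump during the
pieces. On this event and given the pieces, the law of $(X_{\sigma_1},\dots,X_{\sigma_k})$
charges every subset of $V^k$ of positive Lebesgue measure, by what we have just proved for
$\nu$. Hence the $k$ sets $X([\sigma_j,\sigma_j+a))$ have a common point with positive
probability.
\end{proof}

\noindent When $X$ is non degenerate, $Y=X$ and $(ii)$ says that no projection
$\langle\xi,X\rangle$, $\xi\ne0$, is a subordinator. The sufficiency of the conditions is then
essentially the known result quoted in the introduction. The new fact is that a single double
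point forces the existence of a resolvent density. In other words, a non degenerate L\'evy
process whose resolvent is not absolutely continuous a.s.~has no double point.

\section{The case of subordinators}\label{sec:sub}

For subordinators, the second condition of Corollary~\ref{cor:inter} disappears.

\begin{corollary}\label{cor:sub}
Let $X^1,\dots,X^k$, $k\ge2$, be independent subordinators, none of which is compound Poisson.
Their closed ranges have a common point in $(0,\infty)$ with positive probability if and only
if $J<\infty$.
\end{corollary}
\begin{proof}
Real numbers with sum 0 that are not all zero include a negative one. So the result for the
ranges themselves follows from Corollary~\ref{cor:inter}. Moreover, if a left limit of a L\'evy
process belongs to a given Borel set, then a.s.~the process hits this set, see Section~I.10 of
\cite{bg}. This allows us to replace the closed ranges by the ranges, one at a time,
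conditionally on the other processes.
\end{proof}

By a {\it regenerative set} we mean the closed range $\cR$ of a subordinator $X$ which is not
compound Poisson, possibly killed at an independent exponential time. Killing is regarded as a
jump to $\infty$. Discrete sets are thus excluded. The renewal measure
$\int_0^\infty\p(X_t\in dx)\,dt$ is determined by the law of $\cR$ up to a constant factor, and
it determines this law, see \cite{be2}. We say that $\cR$ is {\it infinitely divisible} if for
each $n$ it has the law of the intersection of $n$ i.i.d.~regenerative sets.

Let $\mu$ be a measure on $(0,\infty]$ with finite tail $\bar\mu(s)=\mu((s,\infty])$, $s>0$.
The {\it random cutout set} associated with $\mu$ is what remains of $[0,\infty)$ after
removing the intervals $(x,x+l)$, where $(x,l)$ runs over a Poisson point process with
intensity $dx\,\mu(dl)$ on $[0,\infty)\times(0,\infty]$. Set
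\begin{equation}\label{eq:cutout}
u_\mu(x)=\exp\left(\int_x^1\bar\mu(s)\,ds\right),\qquad x>0.
\end{equation}
It is proved in \cite{ffs}, see also Chapter~7 of \cite{be2}, that the cutout set is
a.s.~$\{0\}$ if $\int_0^1u_\mu(x)\,dx=\infty$, and that otherwise it is a regenerative set with
renewal density $u_\mu$. (An atom of $\mu$ at $\infty$ only cuts the set at an independent
exponential level.) In the second case the set is infinitely divisible, being the intersection
of $n$ independent cutout sets associated with $\mu/n$.

To prove the converse we need the renewal measure of an intersection. The formula below goes
back to \cite{ha} and \cite{ffm} under regularity assumptions. The point here is that the
existence of the density is part of the conclusion.

\begin{lemma}\label{lem:power}
Let $\cR_1,\dots,\cR_n$, $n\ge2$, be i.i.d.~regenerative sets with renewal measure $U$. Assume
that $\cR=\cR_1\cap\dots\cap\cR_n$ has the law of a regenerative set in the above sense. Then
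$U$ has a density $u$, and $u^n$ is a renewal density of $\cR$.
\end{lemma}
\begin{proof}
Let $X^1,\dots,X^n$ be the underlying subordinators. Denote by $U^0$ and $U^1$ the renewal
measure and the 1-resolvent measure of their unkilled version. Since $\cR\ne\{0\}$,
Corollary~\ref{cor:sub} and Lemma~\ref{lem:Lk} show that $U^1$ has a density in $L^n$. As
$U\le U^0=U^1+U^1*U^0$, the measure $U$ has a density $u\in L^n_{\rm loc}(\R)$, which vanishes
on $(-\infty,0)$.

For $\eps>0$ and $x\ge0$, define
\[\ell^j_\eps(x)=\frac1\eps\int_0^\infty\ind_{\{x\le X^j_t<x+\eps\}}dt,\qquad
L_\eps(dx)=\ell^1_\eps(x)\cdots\ell^n_\eps(x)\,dx.\]
Set also $u_\eps(x)=U([x,x+\eps])/\eps$ and $\bar u_\eps(x)=U([x-\eps,x+\eps])/\eps$, $x\in\R$.
These functions converge in $L^n_{\rm loc}(\R)$ to $u$ and $2u$ respectively. We have
$\e(L_\eps(dx))=u_\eps(x)^ndx$ on $[0,\infty)$ and, by the Markov property,
\[\e(\ell^j_\eps(x)\ell^j_\eps(y))\le u_\eps(x)\bar u_\eps(y-x)+u_\eps(y)\bar u_\eps(x-y).\]
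Raising this to the power $n$, we obtain for all $b,\eta>0$,
\begin{equation}\label{eq:second}
\e\left(\iint_{[0,b]^2}\ind_{\{|x-y|\le\eta\}}L_\eps(dx)L_\eps(dy)\right)
\le2^n\int_0^bu_\eps(x)^ndx\int_{-\eta}^\eta\bar u_\eps(z)^ndz.
\end{equation}

Fix $0<a<b$ and let $\gamma=\inf(\cR\cap(a,\infty))\le\infty$. We claim that
\begin{equation}\label{eq:gap}
\lim_{\eps\downarrow0}\e\left(L_\eps((a,\gamma\wedge b))\right)=0.
\end{equation}
The compact interval $[a+\eta,\gamma\wedge b-\eta]$ does not meet $\cR$. For small $\eps$ it
therefore contains no point within distance $\eps$ of all the sets $\cR_j$, and its
$L_\eps$-mass is 0. This mass is bounded in $L^2$ by (\ref{eq:second}) with $b$ in place of
$\eta$, so it tends to 0 in $L^1$. The rest of $(a,\gamma\wedge b)$ is covered by two random
subintervals of $[0,b]$ of length at most $\eta$. The second moment of the mass of each of them
is bounded by (\ref{eq:second}), which tends to 0 as $\eps\downarrow0$ and then
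$\eta\downarrow0$. This proves (\ref{eq:gap}).

Let $T_j(x)=\inf\{t:X^j_t>x\}$. On $\{\gamma<\infty\}$, the point $\gamma$ is a.s.~a limit from
the right of points of $\cR$, hence $X^j_{T_j(\gamma)}=\gamma$ for all $j$. Moreover, on this
event, the processes $X^j_{T_j(\gamma)+\cdot}-\gamma$ are independent copies of $X^1$,
independent of $\gamma$. To see this, note that for fixed $x$, the event $\{\gamma<x\}$ and the
value of $\gamma$ on it are determined by the $X^j$ stopped at the times $T_j(x)$. We may then
apply the strong Markov property at these times, with $x$ the first multiple of $2^{-m}$ above
$\gamma$, and let $m\to\infty$ by right continuity. Consequently, for every bounded measurable
$f$ with compact support,
\[\e\left(\int_{[\gamma,\infty)}f\,dL_\eps\right)
=\e\left(\ind_{\{\gamma<\infty\}}\int_0^\infty f(\gamma+y)u_\eps(y)^ndy\right).\]
We let $\eps\downarrow0$ and use (\ref{eq:gap}). The measure $\nu(dx)=u(x)^ndx$ thus satisfies
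\[\nu=\ind_{[0,a]}\nu+\p(\gamma\in\cdot\,,\,\gamma<\infty)*\nu.\]
The renewal measure $U_\cR$ of $\cR$ satisfies the same equation, by the strong Markov property
at the first passage above $a$. Since $\gamma\ge a$, we can iterate these equations and take
Laplace transforms, which we denote by a hat. This gives, for all $a,\lambda>0$,
\[\frac{\hat\nu(\lambda)}{\hat U_\cR(\lambda)}
=\frac{\int_{[0,a]}e^{-\lambda x}\nu(dx)}{\int_{[0,a]}e^{-\lambda x}U_\cR(dx)}.\]
The right hand side lies within a factor $e^{\lambda a}$ of $\nu([0,a])/U_\cR([0,a])$. Letting
$a\downarrow0$, we see that the left hand side does not depend on $\lambda$. So $\nu$ is
proportional to $U_\cR$.
\end{proof}

\begin{theorem}\label{th:ffs}
A regenerative set is infinitely divisible if and only if it has the law of a random cutout
set.
\end{theorem}
\begin{proof}
Sufficiency was recalled above. Let $\cR$ be infinitely divisible. By Lemma~\ref{lem:power}, it
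has a renewal density $u$, and for each $n$, the function $u^{1/n}$ is the renewal density of
some possibly killed subordinator. We will prove that $-\log u$ is a.e.~equal to a concave non
decreasing function on $(0,\infty)$. Its right derivative is then the tail of a measure $\mu$
on $(0,\infty]$, and $u$ is proportional to the function $u_\mu$ of (\ref{eq:cutout}), which is
the desired conclusion.

Let us first check that $u$ is essentially bounded away from 0 on compact subsets of
$(0,\infty)$. Let $q$ be the density of the 1-resolvent measure of the subordinator of $\cR$.
Since $t^2e^{-t}/2\le1$, we have $u\ge q*q*q$, a.e. The support of $q(x)dx$ is a closed
semigroup with arbitrarily small positive elements, so it is $[0,\infty)$. The function $q*q$
is lower semicontinuous and it is positive at points arbitrarily close to 0. Hence $q*q*q$ is
lower semicontinuous and positive on $(0,\infty)$, as required.

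Let $\rho_n(dx)=\mathrm{d}_n\delta_0(dx)+\bar\pi_n(x)\,dx$, where $\mathrm{d}_n$ is the drift
of the subordinator with renewal density $u^{1/n}$, and $\bar\pi_n$ is the tail of its L\'evy
measure, killing rate included. Its Laplace exponent is $\lambda\hat\rho_n(\lambda)$, so that
\begin{equation}\label{eq:sonine}
\rho_n*u^{1/n}=1,\quad\mbox{a.e.~on $(0,\infty)$.}
\end{equation}
Since $u^{1/n}\le1+u$ and $u^{1/n}\to1$, a.e., we derive from (\ref{eq:sonine}) that
$\hat\rho_n(\lambda)\to1$ for all $\lambda>0$. Hence $\rho_n([0,x])\to1$ for all $x>0$. Now set
$w_n=n(1-u^{1/n})$ on $(0,\infty)$. This sequence increases to $w=-\log u$, and $w_n\ge-u$. By
(\ref{eq:sonine}),
\[\rho_n*w_n(x)=n\left(\rho_n([0,x])-1\right)=:G_n(x),\quad\mbox{a.e.,}\]
and $G_n$ is concave and non decreasing on $(0,\infty)$.

We next show that $w$ is integrable near 0. Let $m_n=\int_0^{1/2}w_n^+(x)\,dx$. The functions
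$w_n-w_n^+\ind_{[0,1/2]}$ are bounded in $L^1([0,2])$, because $-u\le w_n\le w$ and $w$ is
essentially bounded above on $[1/2,2]$. Hence there is a constant $K$ such that for all $n$,
\[\rho_n([0,1/2])\,m_n-K\le\int_0^1G_n(x)\,dx\le\int_1^2G_n(x)\,dx\le\rho_n([1/2,2])\,m_n+K.\]
As $\rho_n([0,1/2])\to1$ and $\rho_n([1/2,2])\to0$, the sequence $m_n$ is bounded. By monotone
convergence, $w_n\to w$ in $L^1([0,b])$ for every $b>0$. Since $\rho_n$ is an approximate
identity on $[0,b]$, it follows that $G_n=\rho_n*w_n\to w$ in $L^1([0,b])$. So along a
subsequence, $w$ is the a.e.~limit of concave non decreasing functions, which ends the proof.
\end{proof}

\section{Remaining questions and perspectives}\label{sec:persp}

Theorem~\ref{th:gen} tells, for every additive L\'evy process, which points are hit with
positive probability. It leaves aside the finer study of the level sets, and in particular the
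following questions.
\begin{itemize}
\item[$\bullet$] Under the conditions of Corollary~\ref{cor:zero}, when do the zeros of $X$ in
$(0,\infty)^N$ accumulate at the origin? For $N=1$ this is the question of the regularity of 0
for itself, which is answered in \cite{br}.
\item[$\bullet$] What is the law of the intersection in Corollary~\ref{cor:sub}, when no
regularity is assumed? Lemma~\ref{lem:power} only deals with identically distributed sets.
\end{itemize}

Let us also point out that the proof of Theorem~\ref{th:law} uses little more than the
independence and the Markov property of the $N$ processes. The commutativity of $\R^d$ enters
afterwards, when increments in different parameters are regrouped. It would be interesting to
know whether resurrection, combined with the theory of approximate groups, also decides which
L\'evy processes on a Lie group have multiple points.

\end{document}
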